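# Every rooted tree is a bubble tree for the Brezis–Nirenberg problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb R^N$, $N\ge7$, be any smooth bounded domain and let $T$ be any finite rooted tree. For small $\varepsilon>0$ we construct a solution of the Brezis–Nirenberg problem with one bubble for each vertex of $T$. The children of a vertex form a cluster of bubbles of the opposite sign on top of the bubble of that vertex. The nodal set is a union of almost round spheres, nested according to $T$. Bubble towers are the case where $T$ is a path. No symmetry or nondegeneracy is assumed.

## 1. Introduction and results

Let $N\ge7$ and let $\Omega\subset\mathbb R^N$ be a smooth bounded domain. We study the problem of Brezis and Nirenberg [BN],

$$-\Delta u=|u|^{p-1}u+\varepsilon u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad p=\tfrac{N+2}{N-2},\tag{1.1}$$

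as $\varepsilon\to0^+$. Put $m=\frac{N-2}2>2$ and $\alpha=(N(N-2))^{m/2}$. Define

$$U_{\delta,\xi}(x)=\frac{\alpha\,\delta^m}{(\delta^2+|x-\xi|^2)^m},\qquad U=U_{1,0},\qquad A=\int_{\mathbb R^N}U^p,\qquad \beta=\frac1{\alpha A}\int_{\mathbb R^N}U^2 .$$

Let $P$ be the projection onto $H^1_0(\Omega)$, so that $\Delta Pw=\Delta w$, and let $\|\cdot\|$ be the norm of $H_0^1(\Omega)$. Write the normalized Green function as $G(x,y)=|x-y|^{2-N}-H(x,y)$. The Robin function $\tau(x)=H(x,x)$ is positive and real analytic, and it tends to $+\infty$ at $\partial\Omega$.

### 1.1 Previous results

- Iacopetti and Vaira [IV] constructed a tower of two bubbles of opposite signs when $\Omega$ is symmetric in each coordinate. They described its nodal domains under an additional hypothesis on the remainder.
- The strongest result on towers known to us is due to Premoselli [Pr]. At a **nondegenerate** critical point of $\tau$, he constructs a tower of $k$ alternating bubbles for every $k$, with sharp pointwise estimates. For radial towers see [AGGPV]. Two-bubble towers are excluded for $N=4,5,6$ in [IP].
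- Musso, Rocci and Vaira [MRV] constructed clusters of negative bubbles at a boundary point. Their clusters sit on a nondegenerate positive solution of (1.1) with $\varepsilon=0$, whose existence is assumed.
- Nodal solutions with single bubbles at distinct points are constructed in [MP, BMP], and more recently in symmetric domains in [PRV, Ra].

### 1.2 Statements

For a vertex $v$ of a rooted tree, $\ell(v)$ denotes its *level* (its distance to the root) and $\pi(v)$ its parent. For distinct points $z_1,\dots,z_k\in\mathbb R^N$ put

$$K_k(z)=m\sum_{i}|z_i|^2+\sum_{i<i'}|z_i-z_{i'}|^{2-N}.$$

Let $g$ be a smooth function on an open subset of a Euclidean space. Let $\mathcal N$ be a compact isolating neighbourhood for the flow of $-\nabla g$ whose Conley index has nonzero reduced $\mathbb Z_2$-homology (see Section 5). We call the set of critical points of $g$ in $\mathcal N$ a **stable critical set**. There are two basic examples.

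(a) An isolated critical point of nonzero degree is stable, because the Euler characteristic of the index equals the degree up to sign [Mc]. This includes nondegenerate critical points.

(b) Suppose $g$ is real analytic and $\{g\le c\}$ is compact for some $c>\inf g$. Then the set of global minima is stable. Indeed, $g$ has finitely many critical values on a compact set, so we can take $\mathcal N=\{g\le\min g+\theta\}$ with $\theta>0$ small.

By (b), the set of minima of $\tau$ is stable **in every domain**.

**Theorem 1.** *Let $T$ be a finite rooted tree with root $o$, and let $\mathcal C$ be a stable critical set of $\tau$, for instance its set of minima. For all small $\varepsilon>0$, problem (1.1) has a solution*

$$u_\varepsilon=\sum_{v}\sigma_vPU_{\delta_v,\xi_v}+\Phi_\varepsilon,\qquad \|\Phi_\varepsilon\|=O\big(\varepsilon^{\frac{N+2}{2(N-4)}}\big),\tag{1.2}$$

*where $v$ runs over $T$ and $\sigma_v=(-1)^{\ell(v)}$. As $\varepsilon\to0$ the following hold.*

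*(i) $\operatorname{dist}(\xi_o,\mathcal C)\to0$ and $\delta_o^{N-4}=(1+o(1))\,\beta\varepsilon/(m\tau(\xi_o))$.*

*(ii) Let $\pi$ be a vertex with children $v_1,\dots,v_k$, $k\geq1$, and put*

$$\hat\delta_\pi=\Big(\frac{\beta\varepsilon\,\delta_\pi^m}{m}\Big)^{\frac1{m-2}},\qquad \hat r_\pi=\big(\hat\delta_\pi^{\,m}\,\delta_\pi^{m+2}\big)^{1/N}.\tag{1.3}$$

*Then $\delta_{v_i}/\hat\delta_\pi\to1$, and the distance from $\big((\xi_{v_i}-\xi_\pi)/\hat r_\pi\big)_{i\le k}$ to the set of minimizers of $K_k$ tends to $0$. In particular $\delta_v$ has exact order $\varepsilon^{\gamma_{\ell(v)}}$, where*

$$\gamma_j=\frac{N-2}{2(N-4)}\Big(\frac{N-2}{N-6}\Big)^j-\frac12 .$$

*(iii) For each non-root vertex $v$, we have $u_\varepsilon=0$ and $\nabla u_\varepsilon\neq0$ on a hypersurface*

$$\Sigma_v=\Big\{\xi_v+\sqrt{\delta_v\delta_{\pi(v)}}\;\varrho_v(\omega)\,\omega:\ \omega\in\mathbb S^{N-1}\Big\},\qquad \varrho_v\to1\text{ in }C^1 .$$

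*These hypersurfaces are disjoint, and $\Sigma_w$ lies inside $\Sigma_v$ exactly when $w$ is a descendant of $v$. The region inside $\Sigma_v$ and outside the hypersurfaces of its children is a nodal domain of sign $\sigma_v$.*

*(iv) The part of $\Omega$ outside all the $\Sigma_v$ is a single nodal domain.*

Thus $u_\varepsilon$ has exactly $|T|$ nodal domains, and their adjacency graph is $T$.

Different trees can also be placed at different points. Let $F$ be a finite rooted forest with set of roots $F_0$. Choose signs $\sigma_v=\pm1$ for the roots, and put $\sigma_v=-\sigma_{\pi(v)}$ for the other vertices. For $d_v>0$ and distinct $\xi_v\in\Omega$, $v\in F_0$, consider the usual reduced energy (see [MP])

$$\Psi(d,\xi)=\frac12\sum_{v\in F_0}\big(d_v^{2m}\tau(\xi_v)-\beta d_v^2\big)-\frac12\sum_{\substack{v,w\in F_0\\ v\ne w}}\sigma_v\sigma_wd_v^md_w^mG(\xi_v,\xi_w).$$

**Theorem 2.** *Let $\mathcal C$ be a stable critical set of $\Psi$. For all small $\varepsilon>0$, problem (1.1) has a solution (1.2), with $v$ running over $F$, such that the distance from $(\varepsilon^{-1/(N-4)}\delta_v,\xi_v)_{v\in F_0}$ to $\mathcal C$ tends to $0$. It satisfies (ii) and (iii). It also satisfies (iv) if all roots have the same sign.*

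**Corollary 3.**

*(a) In every $\Omega$, for every $k$ and all small $\varepsilon$, problem (1.1) has at least $T_k$ pairs $\pm u$ of solutions with exactly $k$ nodal domains. Here $T_k\sim c\,k^{-3/2}(2.955\ldots)^k$ is the number of unlabelled rooted trees with $k$ vertices [Ot].*

*(b) In every $\Omega$, Theorem 2 applies to any two trees whose roots have opposite signs. The solution has exactly $|F|$ nodal domains.*

*(c) Suppose that $0\in\Omega$, that $\Omega$ is invariant under a group $\Gamma\subset O(N)$ whose only fixed point is $0$, and that $T$ is a path rooted at one end. Then the conclusions of Theorem 1 hold with $\mathcal C=\{0\}$, whether or not this set is stable. All $\xi_v$ equal $0$, and $u_\varepsilon$ is $\Gamma$-invariant.*

### 1.3 What is new

The two-vertex case of Corollary 3(c) gives the main theorem of [IV], together with its nodal description and without the extra hypothesis. Theorem 1 for a path and a nondegenerate critical point gives the Brezis–Nirenberg existence theorem of [Pr]. Beyond these results we obtain:

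1. branching bubble trees of arbitrary shape, which to our knowledge have not been constructed before for (1.1);
2. towers of any height, and all other trees, in every smooth bounded domain;
3. towers and trees at several points simultaneously;
4. the exact nodal set, with any prescribed nesting of spheres.

We do not claim to classify all possible blow-up.

The mechanism is the following. A bubble pushes its children away from its centre, while siblings attract each other. These forces balance at distance $\hat r_\pi$, which is much larger than the radius of the children's nodal spheres.

The idea of splitting the remainder by levels comes from [IV] and [MPV]. A balance between a quadratic potential and mutual attraction also produces the clusters in [PV, MRV]. Our main estimate is Proposition 7. It computes the force on each bubble at that bubble's own order of magnitude, using only $H^1$ and unweighted $L^\infty$ bounds. The resulting finite-dimensional problem is a saddle, and rotation invariance makes it degenerate. We solve it with the Conley index.

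## 2. Scales and elementary estimates

We work with a forest $F$ whose levels are $0,\dots,L$. Put $f(s)=|s|^{p-1}s$, $2^*=p+1$ and $q=\frac{2N}{N+2}$. Note that

$$1<p<2,\qquad m(p-1)=2,\qquad N/2^*=m,\qquad N/q=m+2.$$

We write $|\cdot|_s$ for the norm of $L^s(\Omega)$, and $a\ll b$ for $a=o(b)$.

### 2.1 Scales

Set $\mu_{-1}=\varepsilon^{-1/(N-4)}$. For $j\ge0$ define

$$t_j=\varepsilon^{\frac2{N-4}\left(\frac m{m-2}\right)^j},\qquad \mu_j=t_j\mu_{j-1},\qquad \eta_j=t_j^{(m+2)/2},$$

$$D_0=t_0^{-1/2},\qquad D_j=t_j^{-\frac12-\frac1N}\ \ (j\ge1),\qquad r_j=\mu_jD_j,\qquad \rho_j=\frac{r_j}{\mu_{j-1}}=t_jD_j .$$

Then $\mu_j=\varepsilon^{\gamma_j}$ and $r_0=1$. Bubbles of level $j$ will have scale $\mu_j$ and mutual distances at least of order $r_j$. The definitions give

$$\varepsilon\mu_j^2=t_j^m=t_{j+1}^{m-2},\qquad \varepsilon\le\mu_{j-1}^{-2},\qquad r_{j+1}\ll\mu_j\ll r_j,\qquad \mu_j\le D_j^{-1}\le t_j^{1/2},\tag{2.1}$$

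$$t_{j+1}^m\le\eta_j^2,\qquad t_j^m\ll\eta_j,\qquad \mu_{j-1}^{-m}\ll\eta_j\mu_j^{-m}\ll\mu_j^{-m}.\tag{2.2}$$

For $j\ge1$ we also have

$$D_j^{2-N}=t_j^m\rho_j^2,\qquad \eta_{j-1}=t_j^{\frac m2-\frac2m}\ll t_j^{\frac12-\frac1N}=\rho_j .\tag{2.3}$$

Indeed, for $N=7$ the two exponents are $\frac9{20}>\frac5{14}$, and for $N\ge8$ the first is at least $\frac56$.

The forces on the scale and on the centre of a bubble of level $j$ will have sizes

$$\Lambda_j^0=t_j^m,\qquad \Lambda_j^1=D_j^{1-N}=\begin{cases}t_0^{m+1/2},&j=0,\\ t_j^{m+1}\rho_j=t_j^{m+\frac32-\frac1N},&j\ge1.\end{cases}$$

For $\iota\in\{0,1\}$, each of the following quantities is $o(\Lambda^\iota_j)$:

$$\eta_j^2,\qquad t_j^{m+1+\iota/2},\qquad t_j^2D_j^{4-N},\qquad D_j^{1-N-\iota},\qquad \eta_{j-1}t_j^{m+\iota}\ \ (j\ge1).\tag{2.4}$$

For the third, use $\Lambda^1_j\ll\Lambda^0_j$ and $t_j^2D_j^3\le t_j^{1/2-3/N}\to0$. For the last, use (2.3).

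Finally, $\Lambda_0^1/\mu_0=\varepsilon t_0$, and $\Lambda_j^1/\mu_j=\varepsilon\mu_jt_j\rho_j$ for $j\ge1$. Hence

$$\Lambda^1_{j+1}/\mu_{j+1}\ll\Lambda^1_j/\mu_j,\qquad r_j\Lambda_j^1/\mu_j=D_j^{2-N}\le t_j^m .\tag{2.5}$$

### 2.2 Configurations

Fix $C_0>1$. A configuration $(\delta_v,\xi_v)_{v\in F}$ with $\xi_v\in\Omega$ is *admissible* if, for each $v$ of level $j$:

- $C_0^{-1}<\delta_v/\mu_j<C_0$ and $\operatorname{dist}(\xi_v,\partial\Omega)>C_0^{-1}$;
- $|\xi_v-\xi_w|>r_j/C_0$ for every other vertex $w$ of level $j$;
- $|\xi_v-\xi_{\pi(v)}|<C_0r_j$ if $j\ge1$.

All estimates below are uniform over admissible configurations.

Write $U_v=U_{\delta_v,\xi_v}$ and $h_v=U_v-PU_v$. The function $h_v$ is harmonic. By the maximum principle,

$$0\le h_v\le U_v,\qquad h_v=\alpha\delta_v^mH(\cdot,\xi_v)+O(\delta_v^{m+2})=O(\delta_v^m).\tag{2.6}$$

This expansion can be differentiated on compact subsets of $\Omega$.

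Put $\partial_v^0=\delta_v\partial_{\delta_v}$, and $\partial_v^i=\delta_v\partial_{\xi_{v,i}}$ for $1\le i\le N$. Let

$$Z_v^i=\partial_v^iU_v,\qquad Y_v^i=-\Delta Z_v^i=f'(U_v)Z_v^i .$$

We always write $\iota=\min(i,1)$. The explicit formulas and the maximum principle give

$$|Z_v^i|\lesssim U_v,\qquad |Z_v^i|\lesssim\delta_v^{m+\iota}(\delta_v+|x-\xi_v|)^{2-N-\iota},\qquad |PZ_v^i-Z_v^i|\lesssim\delta_v^{m+\iota}.\tag{2.7}$$

We also have $\int_{\mathbb R^N} U_v^p=A\delta_v^m$, $|U_v|_1\lesssim\delta_v^m$ and $|U_v|_q\lesssim\delta_v^2$.

At level $j$ we use the norms

$$\|\phi\|_j=\|\phi\|+\mu_j^m|\phi|_\infty,\qquad \|g\|_j^*=|g|_q+\mu_j^{m+2}|g|_\infty .$$

They decrease with $j$. By the Hölder and Sobolev inequalities,

$$\big\||\phi|^{p-1}\psi\big\|_j^*\lesssim\|\phi\|_j^{p-1}\|\psi\|_j.\tag{2.8}$$

### 2.3 Interactions

For $x,y\ge0$ let

$$M(x,y)=\min(x^{p-1}y,\,xy^{p-1})=\max(x,y)^{p-1}\min(x,y).$$

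This function is increasing, concave and subadditive in each variable. For real numbers we have

$$|f'(a+r)-f'(a)|\lesssim|r|^{p-1},\qquad |a|\,|f'(a+r)-f'(a)|\lesssim M(|a|,|r|),\tag{2.9}$$

$$\Big|f\Big(\sum_k a_k\Big)-\sum_k f(a_k)\Big|\lesssim\sum_{k\ne k'}M(|a_k|,|a_{k'}|),\tag{2.10}$$

$$|f(a+r)-f(a)-f'(a)r-f(r)|\lesssim\min(|a|,|r|)^{p-1}|r|.\tag{2.11}$$

Each follows by expanding around the term of largest modulus.

**Lemma 4.** *Let $\ell(v)=j$.*

*(a) $\|M(\mu_{j-1}^{-m},U_v)\|_j^*\lesssim\eta_j$.*

*(b) If $w\ne v$ has level $j$, then*

$$\min(U_v,U_w)\lesssim\mu_{j-1}^{-m},\qquad \mu_{j-1}^{-2}\int U_vU_w\lesssim t_j^2D_j^{4-N}.$$

*In particular, $M(U_v,U_w)\lesssim M(\mu_{j-1}^{-m},U_v)+M(\mu_{j-1}^{-m},U_w)\le\mu_{j-1}^{-2}(U_v+U_w)$.*

*(c) If $\ell(w)>j$, then*

$$\int U_w^pU_v+\int U_v^pU_w+\mu_{j-1}^{-2}\int U_vU_w\lesssim\eta_j^2.$$

*Proof.* (a) After rescaling by $\mu_j$, we must bound $M(t_j^m,U)$ in $L^q\cap L^\infty(\mathbb R^N)$. It is at most $Ct_j^m(1+|y|)^{-4}$ for $|y|\le t_j^{-1/2}$, and at most $Ct_j^2|y|^{2-N}$ elsewhere. Since $4q<N<(N-2)q$, both pieces have $L^q$ norm $O(t_j^{(m+2)/2})$. The supremum is $O(t_j^m)$.

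(b) Every point is at distance $\gtrsim r_j$ from one of the two centres. Hence $\min(U_v,U_w)\lesssim\mu_j^{-m}D_j^{2-N}\le\mu_{j-1}^{-m}$. Also,

$$\int U_vU_w\lesssim\mu_j^{N-2}\int|x-\xi_v|^{2-N}|x-\xi_w|^{2-N}dx\lesssim\mu_j^{N-2}r_j^{4-N}=\mu_j^2D_j^{4-N}.$$

(c) Integrating by parts on $\mathbb R^N$ gives $\int U_v^pU_w=\int U_w^pU_v\lesssim\delta_w^m\mu_j^{-m}\lesssim t_{j+1}^m$. Next,

$$\int U_vU_w\lesssim\delta_w^m\sup_\xi\int|x-\xi|^{2-N}U_v\,dx\lesssim\delta_w^m\mu_j^{2-m}\lesssim\mu_j^2t_{j+1}^m.$$

Now use (2.2). ∎

## 3. Reduction, one level at a time

Put $\mathcal S(u)=-\Delta u-f(u)-\varepsilon u$. This is the derivative of

$$J(u)=\int_\Omega\Big(\tfrac12|\nabla u|^2-\tfrac1{2^*}|u|^{2^*}-\tfrac\varepsilon2u^2\Big).$$

Let $W_j=\sum_{\ell(v)\le j}\sigma_vPU_v$. For $\Phi\in H^1_0(\Omega)$ and $c=(c_v^i)$, with $\ell(v)\le j$ and $0\le i\le N$, define

$$\mathcal F_j(\Phi,c)=\Big(\mathcal S(W_j+\Phi)-\sum_{v,i}c_v^iY_v^i,\ \ \Big(\int_\Omega Y_v^i\Phi\Big)_{v,i}\Big).$$

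The first component lies in $H^{-1}(\Omega)$. The map $\mathcal F_j$ is $C^1$, jointly with the configuration. Let $\mathcal L_j=D\mathcal F_j(0,0)$.

**Lemma 5.** *For small $\varepsilon$, the operator $\mathcal L_j$ is invertible. If $\mathcal L_j(\phi,e)=(g,\omega)$, then*

$$\|\phi\|+|e|\lesssim\|g\|_{H^{-1}}+|\omega|,\qquad \|\phi\|_j+|e|\lesssim\|g\|_j^*+|\omega| .$$

*Proof.* The first estimate is standard, and we recall the argument. For $v\ne w$ we have

$$\frac{\delta_v}{\delta_w}+\frac{\delta_w}{\delta_v}+\frac{|\xi_v-\xi_w|^2}{\delta_v\delta_w}\to\infty,$$

so $|U_w^{p-1}U_v|_q\to0$. By (2.6) and (2.9),

$$\big|(f'(W_j)-f'(U_v))U_v\big|_q\to0\qquad(\ell(v)\le j).\tag{3.1}$$

For the same reason, the matrix $\big(\int_\Omega Y_w^{i'}PZ_v^i\big)$ tends to a positive diagonal matrix.

Suppose that $\varepsilon\to0$, $\|\phi\|+|e|=1$ and $\mathcal L_j(\phi,e)\to0$ along a sequence. Test the equation

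$$-\Delta\phi-f'(W_j)\phi-\varepsilon\phi=g+\sum e_v^iY_v^i\tag{3.2}$$

with $PZ_v^i$. By (2.7) and (3.1) the left side contributes $o(1)$, so $e\to0$.

By (3.1), any weak limit of $\delta_v^m\phi(\xi_v+\delta_v\,\cdot)$ in $D^{1,2}(\mathbb R^N)$ lies in the kernel of $-\Delta-f'(U)$. This kernel is spanned by the $N+1$ parameter derivatives of $U$ [BE]. Since $\omega\to0$, the limit is orthogonal to the kernel, so it vanishes. Thus $\int U_v^{p-1}\phi^2\to0$ for each $v$ of level at most $j$. Testing (3.2) with $\phi$ now gives $\|\phi\|\to0$, a contradiction.

Since $\mathcal L_j$ is Fredholm of index zero, it is invertible.

For the second estimate, note that $f'(W_j)+\varepsilon\lesssim\mu_j^{-2}$ and $|Y_v^i|\lesssim\mu_j^{-m-2}$. So $|\phi|$, extended by zero, satisfies

$$-\Delta|\phi|\le C\mu_j^{-2}|\phi|+|g|_\infty+C|e|\mu_j^{-m-2}\quad\text{in }\mathbb R^N.$$

The local bound for subsolutions [GT, Theorem 8.17], applied on balls of radius $\mu_j$, gives $\mu_j^m|\phi|_\infty\lesssim|\phi|_{2^*}+\mu_j^{m+2}|g|_\infty+|e|$. ∎

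**Proposition 6.** *For small $\varepsilon$ and $0\le j\le L$ there is a zero $(\Phi_j,c_j)$ of $\mathcal F_j$, which is a $C^1$ function of the configuration, with the following property. Put $u_j=W_j+\Phi_j$, $u_{-1}=\Phi_{-1}=0$ and $c_{-1}=0$. Extend $c_{j-1}$ by zero, and let*

$$g_j=f(u_j)-f(u_{j-1})-\sum_{\ell(w)=j}\sigma_wU_w^p+\varepsilon(u_j-u_{j-1}).$$

*Then*

$$\|\Phi_j-\Phi_{j-1}\|_j+|c_j-c_{j-1}|+\|g_j\|_j^*\lesssim\eta_j .\tag{3.3}$$

*Proof.* We use induction on $j$. The estimates for the lower levels give $\|\Phi_{j-1}\|_j\lesssim\eta_0$ and $|\Phi_{j-1}|+|u_{j-1}|\lesssim\mu_{j-1}^{-m}$.

Put $V=\sum_{\ell(w)=j}\sigma_wPU_w$ and $\tilde u=u_{j-1}+V=W_j+\Phi_{j-1}$. The equation $\mathcal F_j(\Phi_{j-1}+\phi,c_{j-1}+e)=0$ reads

$$\mathcal L_j(\phi,e)=(\mathcal R+\mathcal Q(\phi),-\omega),\tag{3.4}$$

where $\omega_v^i=\int_\Omega Y_v^i\Phi_{j-1}$ and

$$\mathcal R=f(\tilde u)-f(u_{j-1})-\sum_{\ell(w)=j}\sigma_wU_w^p+\varepsilon V,\qquad \mathcal Q(\phi)=f(\tilde u+\phi)-f(\tilde u)-f'(W_j)\phi .$$

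If $\ell(v)<j$, then $\omega_v^i=0$. If $\ell(v)=j$, then $|\omega_v^i|\lesssim\mu_j^m\mu_{j-1}^{-m}\le\eta_j$.

To estimate $\mathcal R$, write $\tilde u=b+\sum_{\ell(w)=j}\sigma_wU_w$. Then $|b-u_{j-1}|\lesssim\mu_j^m$ and $|b|\lesssim\mu_{j-1}^{-m}$. By (2.10) and Lemma 4(b),

$$|\mathcal R|\lesssim\sum_{\ell(w)=j}\big(M(\mu_{j-1}^{-m},U_w)+\varepsilon U_w\big)+\mu_{j-1}^{-2}\mu_j^m .$$

By (2.1), $\|\varepsilon U_w\|_j^*\lesssim t_j^m$ and $\mu_{j-1}^{-2}\mu_j^m=t_j^2\mu_j^{m-2}\le\eta_j$. With Lemma 4(a) we get $\|\mathcal R\|_j^*\lesssim\eta_j$.

We have $\mathcal Q(0)=0$, and (2.8) and (2.9) give

$$\|\mathcal Q(\phi)-\mathcal Q(\phi')\|_j^*\lesssim(\eta_0+\|\phi\|_j+\|\phi'\|_j)^{p-1}\|\phi-\phi'\|_j .$$

By Lemma 5 and the contraction principle, (3.4) has a solution with $\|\phi\|_j+|e|\lesssim\eta_j$. Since $g_j=\mathcal R+\mathcal Q(\phi)+(f'(W_j)+\varepsilon)\phi$, we obtain (3.3).

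Finally, $\|D\mathcal F_j(\Phi,c)-\mathcal L_j\|\lesssim\|\Phi\|^{p-1}$ in the energy norms. So for a fixed small $\theta>0$, the map $\mathcal F_j$ is injective on $\{\|\Phi\|<\theta\}$ and has invertible derivative there. Our zero is the only one in that set, and the implicit function theorem gives its $C^1$ dependence on the configuration. ∎

From now on write $W=W_L$, $\Phi=\Phi_L$, $u=u_L$ and $c=c_L$. Summing (3.3) and using (2.2), we get

$$\|\Phi-\Phi_{j-1}\|\lesssim\eta_j,\qquad |\Phi_j|_\infty\lesssim\eta_j\mu_j^{-m},\qquad |c_v^i|\lesssim\eta_{\ell(v)} .\tag{3.5}$$

In particular $\|\Phi\|\lesssim\eta_0$, which is the bound in (1.2).

Let $I=J(u)$, viewed as a function of the configuration. Differentiating the constraints $\int Y_w^{i'}\Phi=0$ gives

$$\partial_v^iI=\sigma_v\langle\mathcal S(u),PZ_v^i\rangle-\sum_{i'}c_v^{i'}\int_\Omega(\partial_v^iY_v^{i'})\,\Phi,\qquad \mathcal S(u)=\sum_{w,i'}c_w^{i'}Y_w^{i'}.\tag{3.6}$$

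Since $|\partial_v^iY_v^{i'}|\lesssim U_v^p$, the vector $(\partial_v^iI)$ is the image of $c$ under a matrix that tends to an invertible diagonal matrix. Therefore **at every critical point of $I$ we have $c=0$, and $u$ solves (1.1).**

## 4. The gradient of the reduced energy

For $v$ of level $j$ define

$$B_v=\sum_{w\ne v,\ \ell(w)\le j}\sigma_wU_w-\sum_{w\in F}\sigma_wh_w .$$

**Proposition 7.** *For $v$ of level $j$,*

$$\delta_v\partial_{\delta_v}I=-\sigma_v\,mA\,\delta_v^mB_v(\xi_v)-\alpha A\beta\,\varepsilon\delta_v^2+o(\Lambda_j^0),$$

$$\delta_v\nabla_{\xi_v}I=-\sigma_vA\,\delta_v^{m+1}\nabla B_v(\xi_v)+o(\Lambda_j^1).$$

*Proof.* Fix $i$, and write $Z=Z_v^i$ and $Y=Y_v^i$. Call a quantity *negligible* if it is $o(\Lambda_j^\iota)$. We bound each error by one of the quantities in (2.4). Put $\psi=\Phi-\Phi_{j-1}$, so that $\|\psi\|\lesssim\eta_j$.

**Step 1: the multipliers and the lower levels.** We have

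$$\int_\Omega U_v^p|\Phi|\lesssim\|\psi\|+\mu_j^m|\Phi_{j-1}|_\infty\lesssim\eta_j.$$

So by (3.5), the sum over $i'$ in the first formula of (3.6) is $O(\eta_j^2)$.

Next, $\mathcal S(u)=-\Delta\Phi-\sum_kg_k$, and $\int\nabla\Phi\cdot\nabla PZ=\int Y\Phi=0$. Hence

$$\langle\mathcal S(u),PZ\rangle=-\sum_k\int_\Omega g_k\,PZ.$$

By (2.7) and (3.3), replacing $PZ$ by $Z$ costs $O(\eta_0\mu_j^{m+\iota})$. For $j=0$ this is $O(D_0^{-N-\iota})$. For $j\ge1$ it is $O(\eta_{j-1}t_j^{m+\iota})$, because $\eta_k\mu_k^{-m-\iota}$ increases with $k$.

For $k<j$, use the $L^\infty$ bound for $g_k$ on the ball $B(\xi_v,\mu_k)$ and its $L^q$ bound outside this ball. By (2.7),

$$\int_\Omega|g_kZ|\lesssim\eta_k\mu_k^{-m-2}\,\mu_j^{m+\iota}\mu_k^{2-\iota}+\eta_k\,\mu_j^{m+\iota}\mu_k^{-m-\iota}\lesssim\eta_{j-1}t_j^{m+\iota}.$$

Therefore

$$\partial_v^iI=-\sigma_v\int_\Omega Z\sum_{k\ge j}g_k+o(\Lambda_j^\iota).\tag{4.1}$$

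**Step 2: the nonlinear terms.** Let $\sum'$ denote the sum over all $w\ne v$ with $\ell(w)\ge j$. Write $u=a+R+\psi$, where

$$a=\sigma_vU_v,\qquad R=b+{\sum}'\sigma_wU_w,\qquad b=u_{j-1}-\sum_{\ell(w)\ge j}\sigma_wh_w .$$

Here $|b|\lesssim\mu_{j-1}^{-m}$ and $|b-u_{j-1}|\lesssim\mu_j^m$. We have the identity

$$\sum_{k\ge j}g_k=f'(a)(u-a)+\varepsilon a+E_1+E_2+E_3+E_4,\tag{4.2}$$

where

$$\begin{aligned}
E_1&=f(a+R+\psi)-f(a+R)-f'(a)\psi,\\
E_2&=f(a+R)-f(a)-f'(a)R-f(R),\\
E_3&=f(R)-f(b)-{\textstyle\sum'}\sigma_wU_w^p,\\
E_4&=f(b)-f(u_{j-1})+\varepsilon\big(b-u_{j-1}+{\textstyle\sum'}\sigma_wU_w+\psi\big).
\end{aligned}$$

We show that each $\int_\Omega|E_nZ|$ is negligible. Recall that $|Z|\lesssim U_v$. By Lemma 4(b) and (c),

$$\mu_{j-1}^{-2}\,{\sum}'\int U_wU_v\quad\text{is negligible.}\tag{4.3}$$

*The term $E_1$.* By (2.9),

$$|E_1|U_v\lesssim M(U_v,|R|)\,|\psi|+U_v^{p-1}\psi^2.$$

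We claim that $|M(U_v,|R|)|_q\lesssim\eta_j$. By subadditivity we may treat each term of $R$ separately. For $b$ and for the bubbles of level $j$, use Lemma 4(a) and (b). If $\ell(w)=k>j$, then $U_v\lesssim\mu_{k-1}^{-m}$, so Lemma 4(a) gives $|M(U_v,U_w)|_q\lesssim\eta_k\le\eta_j$. This proves the claim, and so $\int|E_1Z|\lesssim\eta_j^2$.

*The term $E_2$.* Apply (2.11), and bound $|R|$ by a constant times its largest term:

$$|E_2|\lesssim\min(U_v,|b|)^{p-1}|b|+{\sum}'\min(U_v,U_w)^{p-1}U_w .$$

By (2.7) and rescaling, the first term contributes at most

$$Ct_j^m\int_{\mathbb R^N}\min(|y|^{-4},t_j^2)\,|y|^{2-N-\iota}dy\lesssim t_j^{m+1+\iota/2}.$$

A term with $\ell(w)=j$ is $\lesssim\mu_{j-1}^{-2}U_w$, so it is covered by (4.3). A term with $\ell(w)>j$ is at most $U_w^p$, so it is covered by Lemma 4(c).

*The term $E_3$.* By (2.10), $|E_3|$ is bounded by terms $M(|b|,U_w)$ and $M(U_{w'},U_w)$, where $w\neq w'$ occur in $\sum'$. The former are $\lesssim\mu_{j-1}^{-2}U_w$ and are covered by (4.3). By Lemma 4(b), so are the latter when $w$ and $w'$ both have level $j$.

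Otherwise we may assume $\ell(w)>j$. Then

$$M(U_{w'},U_w)U_v\le U_{w'}^{p-1}U_wU_v\le\begin{cases}(U_{w'}^p+U_v^p)\,U_w,&\ell(w')=j,\\ (U_{w'}^p+U_w^p)\,U_v,&\ell(w')>j.\end{cases}$$

In both cases the integral is $O(\eta_j^2)$ by Lemma 4(c).

*The term $E_4$.* Since $\varepsilon\le\mu_{j-1}^{-2}$, we have

$$|E_4|\lesssim\mu_{j-1}^{-2}\big(\mu_j^m+{\textstyle\sum'}U_w\big)+\varepsilon|\psi|.$$

Now use (4.3) together with

$$\mu_{j-1}^{-2}\mu_j^m|U_v|_1\lesssim t_j^2\mu_j^{N-4}\le t_j^2D_j^{4-N},\qquad \varepsilon\int|\psi|U_v\lesssim\varepsilon\mu_j^2\eta_j\le\eta_j^2 .$$

**Step 3: the main terms.** Differentiating $\int_{\mathbb R^N}U_v^2=\alpha A\beta\delta_v^2$ shows that $\int_{\mathbb R^N}U_vZ$ equals $\alpha A\beta\delta_v^2$ for $i=0$ and vanishes for $i\ge1$. The integral over $\mathbb R^N\setminus\Omega$ is $O(\mu_j^{2m})$, and $\varepsilon\mu_j^{2m}\le t_j^2D_j^{4-N}$. This accounts for the term $\varepsilon a$ in (4.2).

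For the first term of (4.2), the relation $\int Y\Phi=0$ and Lemma 4(c) give

$$\int_\Omega Zf'(a)(u-a)=\int_\Omega Y(W-a)=\int_\Omega YB_v+O(\eta_j^2).$$

Define

$$\mathcal M(\chi)=mA\delta_v^m\chi(\xi_v)\ \ \text{if }i=0,\qquad \mathcal M(\chi)=A\delta_v^{m+1}\partial_i\chi(\xi_v)\ \ \text{if }i\ge1.$$

It remains to show that $\int_\Omega YB_v-\mathcal M(B_v)$ is negligible.

Since $Y=\partial_v^i(U_v^p)$, we have $\int_{\mathbb R^N}Y=mA\delta_v^m$ for $i=0$. For $i\ge1$, the function $Y$ is odd about $\xi_v$, and $\int_{\mathbb R^N}Y\,(x-\xi_v)\,dx$ is $A\delta_v^{m+1}$ times the $i$-th coordinate vector. Moreover

$$|Y|\lesssim\delta_v^{m+2+\iota}(\delta_v+|x-\xi_v|)^{-N-2-\iota}.$$

Suppose that $s\ge\mu_j$ and that $|\nabla^n\chi|\lesssim\Theta s^{-n}$ on $B(\xi_v,s)\subset\Omega$ for $n=0,1,2$. Taylor's formula of order $\iota$ gives

$$\int_{B(\xi_v,s)}Y\chi=\mathcal M(\chi)+O\big(\Theta\mu_j^m(\mu_j/s)^{1+\iota}\big).\tag{4.4}$$

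Suppose also that $|\chi|\lesssim\Theta$ in $\Omega$, or that $|\chi|\lesssim\Theta s^{N-2}|x-\xi|^{2-N}$ for some point $\xi$. Then the integral over $\Omega\setminus B(\xi_v,s)$ is $O(\Theta\mu_j^m(\mu_j/s)^2)$, so (4.4) holds for the integral over $\Omega$.

We apply this to each term $\chi$ of $B_v$.

- If $j\ge1$ and $\chi$ is some $h_w$ or a bubble of level less than $j$, take $s=\mu_{j-1}$ and $\Theta=\mu_{j-1}^{-m}$. The error is $O(t_j^{m+1+\iota})$.
- If $\chi$ is another bubble of level $j$, or if $j=0$ and $\chi=h_w$, take $s$ to be a small fixed multiple of $r_j$ and $\Theta=\mu_j^mr_j^{2-N}$. The error is $O(D_j^{1-N-\iota})$.

Both errors are negligible. Together with (4.1) and (4.2), this proves the proposition. ∎

We now evaluate $B_v$.

**Roots.** Write $\delta_v=\mu_0d_v$ for $v\in F_0$. By (2.6), in $C^1$ near $\xi_v$ we have

$$B_v=\alpha\mu_0^m\Big(\sum_{w\in F_0\setminus\{v\}}\sigma_wd_w^mG(\cdot,\xi_w)-\sigma_vd_v^mH(\cdot,\xi_v)+o(1)\Big).$$

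Since $H$ is symmetric, Proposition 7 gives

$$\nabla_{(d_v,\xi_v)}I=\alpha A\,t_0^m\big(\nabla_{(d_v,\xi_v)}\Psi+o(1)\big).\tag{4.5}$$

**Other vertices.** Let $\ell(v)=j\ge1$ and $\pi=\pi(v)$. Since $|\xi_v-\xi_\pi|\lesssim\rho_j\delta_\pi\ll\delta_\pi$,

$$U_\pi(\xi_v)=(\alpha+o(1))\delta_\pi^{-m},\qquad \nabla U_\pi(\xi_v)=-(2m\alpha+o(1))\,\delta_\pi^{-m-2}(\xi_v-\xi_\pi).$$

In Proposition 7 we may discard contributions $o(\mu_{j-1}^{-m})$ to $B_v(\xi_v)$ and contributions $o(\rho_j\mu_{j-1}^{-m-1})$ to $\nabla B_v(\xi_v)$.

Let $\chi$ be some $h_w$, or a bubble other than $U_\pi$ of level less than $j$. A bubble of level $j-1$ other than $U_\pi$ is centred at distance $\gtrsim r_{j-1}$ from $\xi_v$. So in all these cases

$$|\chi(\xi_v)|+\mu_{j-1}|\nabla\chi(\xi_v)|\lesssim\mu_{j-2}^{-m}=t_{j-1}^m\mu_{j-1}^{-m}\ll\rho_j\mu_{j-1}^{-m},$$

by (2.2) and (2.3). These terms can be discarded.

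The other bubbles of level $j$ have values $O(\rho_j^2\mu_{j-1}^{-m})$ at $\xi_v$. Those that are not siblings of $v$ lie at distance $\gtrsim r_{j-1}\gg r_j$. Their gradients are therefore $o(\mu_j^mr_j^{1-N})=o(\rho_j\mu_{j-1}^{-m-1})$.

The parent has sign $-\sigma_v$ and the siblings have sign $\sigma_v$. We conclude that

$$\delta_v\partial_{\delta_v}I=\alpha A\Big(m\frac{\delta_v^m}{\delta_\pi^m}-\beta\varepsilon\delta_v^2\Big)+o(t_j^m),\tag{4.6}$$

$$\nabla_{\xi_v}I=-\alpha A\,\nabla_{\xi_v}\Big(\frac{m\,\delta_v^m}{\delta_\pi^{m+2}}|\xi_v-\xi_\pi|^2+\sum_{\substack{w\ne v\\ \pi(w)=\pi}}\frac{\delta_v^m\delta_w^m}{|\xi_v-\xi_w|^{N-2}}\Big)+o\Big(\frac{\Lambda_j^1}{\mu_j}\Big).\tag{4.7}$$

In particular,

$$|\delta_v\partial_{\delta_v}I|\lesssim t_j^m,\qquad |\nabla_{\xi_v}I|\lesssim\Lambda_j^1/\mu_j.\tag{4.8}$$

## 5. Existence of a critical point

### 5.1 Coordinates adapted to the forest

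Let $x=(d_v,\xi_v)_{v\in F_0}$. For non-root $v$, define recursively, using (1.3),

$$\delta_v=s_v\hat\delta_{\pi(v)},\qquad \xi_v=\xi_{\pi(v)}+\hat r_{\pi(v)}z_v .$$

Let $\lambda=(x,s,z)$ range over a fixed compact set on which $d_v,s_v>0$, the roots are distinct points of $\Omega$, and siblings have distinct $z_v$. By induction and (2.1), $\hat\delta_{\pi(v)}$ has exact order $\mu_{\ell(v)}$ and $\hat r_{\pi(v)}$ has exact order $r_{\ell(v)}$. So the configuration is admissible for a fixed $C_0$ and small $\varepsilon$. Write $\tilde I(\lambda)$ for $I$ in these coordinates.

For a vertex $\pi$, let $s^\pi$ and $z^\pi$ collect the variables of its children. Put

$$K(s^\pi,z^\pi)=m\sum_vs_v^m|z_v|^2+\frac12\sum_{v\ne w}s_v^ms_w^m|z_v-z_w|^{2-N},$$

where the sums run over these children.

**Lemma 8.** *Uniformly in $\lambda$, and with $\pi=\pi(v)$,*

$$\begin{aligned}
\nabla_x\tilde I&=\alpha A\,t_0^m\,\big(\nabla\Psi(x)+o(1)\big),\\
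\partial_{s_v}\tilde I&=\alpha A\,m\,s_v^{-1}(\hat\delta_\pi/\delta_\pi)^m\,\big(s_v^m-s_v^2+o(1)\big),\\
\nabla_{z_v}\tilde I&=-\alpha A\,(\hat\delta_\pi/\hat r_\pi)^{N-2}\,\big(\nabla_{z_v}K(s^\pi,z^\pi)+o(1)\big).
\end{aligned}$$

*Proof.* By (1.3),

$$\beta\varepsilon\hat\delta_\pi^2=m(\hat\delta_\pi/\delta_\pi)^m,\qquad \hat\delta_\pi^m\delta_\pi^{-m-2}\hat r_\pi^2=(\hat\delta_\pi/\hat r_\pi)^{N-2}.$$

For $j=\ell(v)$, these two quantities have exact orders $t_j^m$ and $r_j\Lambda_j^1/\mu_j$. So (4.5)–(4.7) give the stated terms. It remains to check that the chain-rule terms coming from the descendants of a vertex are smaller.

Let $v$ have level $j\ge0$. Varying $s_v$ (or $d_v$, for a root) changes the scale of a descendant $w$ at rate $O(\delta_w)$, and its centre at rate $O(r_{j+1})$. By (4.8) and (2.5), this contributes $O(t_{j+1}^m)=o(t_j^m)$.

Varying $z_v$ (or $\xi_v$, for a root) translates the descendants at rate $O(r_j)$. This contributes $O(r_j\Lambda^1_{j+1}/\mu_{j+1})=o(r_j\Lambda_j^1/\mu_j)$. ∎

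Divide each component of $-\nabla\tilde I$ by the absolute value of its prefactor in Lemma 8. We obtain a continuous vector field $X_\varepsilon$ such that

$$X_\varepsilon\cdot\nabla\tilde I<0\quad\text{wherever }\nabla\tilde I\ne0.\tag{5.1}$$

As $\varepsilon\to0$, it converges uniformly to

$$X_0(\lambda)=\Big(-\nabla\Psi(x),\ \ (s_v^2-s_v^m)_v,\ \ \big(\nabla_{z^\pi}K(s^\pi,z^\pi)\big)_\pi\Big).$$

### 5.2 The index argument

A compact set is an *isolating neighbourhood* for a smooth vector field if every complete orbit contained in it lies in its interior. We use the following properties of its Conley index [Co, Sa].

- The index is trivial if the set contains no complete orbit.
- The index is constant along continuous families of flows for which the set remains isolating.
- The index of a product flow is the smash product of the indices.
- For a compact domain $Q$ with smooth boundary, the index is $Q/\partial Q$ if the field points strictly outward. It is $Q\sqcup\{\mathrm{pt}\}$ if the field points strictly inward.

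An isolating neighbourhood remains isolating under $C^0$-small smooth perturbations of the field. Otherwise, by the Arzelà–Ascoli theorem, complete orbits touching its boundary would converge to such an orbit of the unperturbed field. Hence the index is also unchanged by such perturbations.

*Proof of Theorem 2, except (iii) and (iv).* Let $\mathcal N$ be the neighbourhood in the definition of $\mathcal C$. For a vertex $\pi$ with $k\ge1$ children, let

$$Q_\pi=\{K_k\le\min K_k+\theta_0\}.$$

The function $K_k$ is real analytic and has compact sublevel sets. So for small $\theta_0>0$, the set $Q_\pi$ is a compact manifold with boundary, and the only critical points of $K_k$ in it are the minimizers. Choose $\theta\in(0,1)$ so small that

$$\nabla_zK(s,z)\cdot\nabla K_k(z)>0\qquad\text{for }z\in\partial Q_\pi,\ s\in[1-\theta,1+\theta]^k,\tag{5.2}$$

for every such $\pi$. Put

$$\mathcal P=\mathcal N\times[1-\theta,1+\theta]^{F\setminus F_0}\times\prod_\pi Q_\pi .$$

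Deform $X_0$ by replacing each $s_v$ by $1+\vartheta(s_v-1)$ in the $z$-components, for $0\le\vartheta\le1$. Consider a complete orbit in $\mathcal P$ of any of these fields.

- Its $x$-component is a complete orbit of $-\nabla\Psi$ in $\mathcal N$, so it avoids $\partial\mathcal N$.
- Its $s$-components avoid $1\pm\theta$, where the field points strictly inward because $m>2$.
- Its $z$-components avoid $\partial Q_\pi$, where the field points strictly outward by (5.2).

So $\mathcal P$ is isolating throughout the deformation.

At $\vartheta=0$ the flow is a product. Its index is the smash product of the index of $\mathcal N$, copies of $S^0$, and the spaces $Q_\pi/\partial Q_\pi$. Each $Q_\pi/\partial Q_\pi$ carries a nonzero $\mathbb Z_2$ fundamental class. By the Künneth formula, the index of $\mathcal P$ for $X_0$ is nontrivial. Hence every smooth field sufficiently close to $X_0$ on $\mathcal P$ has a complete orbit in $\mathcal P$.

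Let $\varepsilon$ be small, and suppose that $\tilde I$ has no critical point in $\mathcal P$. By (5.1) and compactness, a sufficiently close smooth approximation $X$ of $X_\varepsilon$ satisfies $X\cdot\nabla\tilde I\le-\kappa<0$ on $\mathcal P$. It is also close to $X_0$, so it has a complete orbit in $\mathcal P$. Along this orbit $\tilde I\to-\infty$, which is impossible.

Thus $\tilde I$ has a critical point $\lambda_\varepsilon\in\mathcal P$. The change of coordinates is a local diffeomorphism, so by Section 3 we obtain a solution of the form (1.2).

Every limit point of $\lambda_\varepsilon$ as $\varepsilon\to0$ is a zero of $X_0$ in $\mathcal P$. At such a zero, $x\in\mathcal C$, all $s_v$ equal $1$, and each $z^\pi$ minimizes $K_k$. This gives the convergence of the root parameters, and (ii). ∎

## 6. The nodal set

We now prove (iii) and (iv). For $v$ of level $j\ge1$ with parent $\pi$, put $n_v=\sqrt{\delta_v\delta_\pi}$. This has exact order $\mu_jt_j^{-1/2}=r_jt_j^{1/N}$, so

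$$r_{j+1}\ll\mu_j\ll n_v\ll r_j\ll\mu_{j-1}.\tag{6.1}$$

Hence the balls $B(\xi_v,4n_v)$ of a given level are disjoint. If $w$ is a child of $v$, then $B(\xi_w,4n_w)\subset B(\xi_v,n_v/4)$.

**Step 1: the necks.** On the annulus $\mathcal A=\{\frac14<|y|<4\}$, let $\bar u(y)=\delta_\pi^mu(\xi_v+n_vy)$. We claim that

$$\bar u\to\sigma_v\alpha\,(|y|^{2-N}-1)\quad\text{in }C^1_{\rm loc}(\mathcal A).\tag{6.2}$$

Write $u=W+\Phi_{j-1}+\psi$, and rescale each term in the same way. The bubbles $U_v$ and $U_\pi$ converge uniformly to $\alpha|y|^{2-N}$ and $\alpha$, respectively. The other terms tend to zero:

- The $h_w$ and the remaining bubbles of level at most $j$ tend to zero uniformly, by the bounds preceding (4.6).
- A bubble $U_w$ of level greater than $j$ is centred at distance $\gtrsim n_v$ from the annulus. It contributes $O((\delta_w/\delta_v)^m)$.
- By (3.5), $\Phi_{j-1}$ contributes $O(\eta_{j-1})$ uniformly.
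- The rescaled $\psi$ has $L^{2^*}(\mathcal A)$ norm $\lesssim(\delta_\pi/n_v)^m\eta_j\lesssim t_j$.

So the convergence in (6.2) holds in $L^{2^*}(\mathcal A)$. Moreover,

$$-\Delta\bar u=\big((\delta_v/\delta_\pi)|\bar u|^{p-1}+\varepsilon n_v^2\big)\bar u,$$

and the potential in brackets tends to zero in $L^{N/2}(\mathcal A)$. The Brezis–Kato iteration [BK] therefore bounds $\bar u$ in $L^s_{\rm loc}(\mathcal A)$ for every finite $s$. It follows that $\Delta\bar u\to0$ in every $L^s_{\rm loc}$, and interior $W^{2,s}$ estimates give (6.2).

The limit in (6.2) has nonvanishing radial derivative and vanishes only on $|y|=1$. So in the shell $\frac12n_v\le|x-\xi_v|\le2n_v$, the zero set of $u$ is a radial graph $\Sigma_v$ as described in (iii). In this shell $u$ has sign $\sigma_v$ inside $\Sigma_v$ and sign $-\sigma_v$ outside it.

**Step 2: there are no other zeros.** For non-root $v$, consider the connected open set

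$$\Omega_v=B(\xi_v,n_v/2)\setminus\bigcup_{\pi(w)=v}\overline B(\xi_w,2n_w).$$

By Step 1, $\sigma_vu>0$ on $\partial\Omega_v$. So $\zeta=\max(-\sigma_vu,0)\,\mathbf 1_{\Omega_v}$ belongs to $H^1_0(\Omega)$.

For every $w\ne v$ we have $\|U_w\|_{L^{2^*}(\Omega_v)}\to0$. Indeed, by (6.1), if $\ell(w)<\ell(v)$ then $\operatorname{diam}\Omega_v\ll\delta_w$, and otherwise $\operatorname{dist}(\xi_w,\Omega_v)\gg\delta_w$. Since $PU_v\ge0$ and $\|\Phi\|\to0$, it follows that $|\zeta|_{2^*}\to0$.

Testing (1.1) with $\zeta$ gives

$$\|\zeta\|^2=|\zeta|_{2^*}^{2^*}+\varepsilon|\zeta|_2^2\le o(1)\|\zeta\|^2 .$$

So $\zeta=0$ for small $\varepsilon$. By the strong maximum principle, $\sigma_vu>0$ in $\Omega_v$.

The region between $\Sigma_v$ and the hypersurfaces of its children is $\Omega_v$ with collars attached. It is connected, $\sigma_vu>0$ in it, and $u=0$ on its boundary. This proves (iii).

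If all roots have the same sign, the same argument applies to

$$\Omega_{\rm out}=\Omega\setminus\bigcup_{\ell(w)=1}\overline B(\xi_w,2n_w),$$

on which all non-root bubbles tend to zero in $L^{2^*}$. This proves (iv) and completes the proof of Theorem 2. ∎

## 7. Proofs of Theorem 1 and Corollary 3

*Proof of Theorem 1.* For a single root, $\Psi$ equals

$$\Psi_1(d,\xi)=\tfrac12\big(d^{2m}\tau(\xi)-\beta d^2\big).$$

Let $\mathcal N$ be the neighbourhood in the definition of $\mathcal C$. For $0\le\vartheta\le1$, consider on $[d_-,d_+]\times\mathcal N$ the fields

$$\Big(\beta d-md^{2m-1}\big(1-\vartheta+\vartheta\tau(\xi)\big),\ \ -\big(1-\vartheta+\tfrac12\vartheta d^{2m}\big)\nabla\tau(\xi)\Big).$$

If $d_->0$ is small and $d_+$ is large, the first component points strictly inward at $d_\pm$. The $\xi$-component of an orbit is a reparametrized orbit of $-\nabla\tau$. So the set is isolating for every $\vartheta$.

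At $\vartheta=0$ the flow is a product and has the same index as $\mathcal N$. At $\vartheta=1$ the field is $-\nabla\Psi_1$. Hence

$$\{(d,\xi):\ \xi\in\mathcal C,\ d^{N-4}=\beta/(m\tau(\xi))\}$$

is a stable critical set of $\Psi_1$, and Theorem 2 applies. ∎

*Proof of Corollary 3.* (a) The rooted tree can be recovered from $\pm u_\varepsilon$. It is the adjacency graph of the nodal domains, rooted at the only domain that touches $\partial\Omega$. So non-isomorphic rooted trees give different pairs of solutions.

(b) In this case

$$\Psi=\Psi_1(d_1,\xi_1)+\Psi_1(d_2,\xi_2)+d_1^md_2^mG(\xi_1,\xi_2).$$

The sublevel sets of $\Psi_1$ at negative levels are compact. Let $\psi_*=\min\Psi_1<0$. Take $(d_1,\xi_1)$ to be a minimizer of $\Psi_1$, fix $\xi_2\ne\xi_1$, and let $d_2$ be small. Since $m>2$, this shows that $\inf\Psi<\psi_*$.

Fix $c$ with $\inf\Psi<c<\psi_*$. On $\{\Psi\le c\}$ we have $\Psi_1(d_i,\xi_i)\le c-\psi_*<0$ for $i=1,2$, because $G>0$. So both pairs $(d_i,\xi_i)$ stay in a compact set. Then $G(\xi_1,\xi_2)$ is bounded, which keeps the two points apart. Hence $\{\Psi\le c\}$ is compact, and the minima of $\Psi$ form a stable critical set.

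By (iii), the non-root vertices give $|F|-2$ nodal domains. There are at least two more, because in $L^{2^*}(\Omega_{\rm out})$ the solution is close to the difference of the two root bubbles, and so takes both signs there.

For the upper bound we use the energy count of [PW, IV]. Let $S$ be the Sobolev constant. Testing (1.1) with the restriction of $u$ to a nodal domain $\mathcal D$ gives $\int_{\mathcal D}|u|^{2^*}\ge(1-o(1))S^{N/2}$. On the other hand, (1.2) gives $\int_\Omega|u|^{2^*}\to|F|S^{N/2}$. So there are at most $|F|$ nodal domains.

(c) For a path, configurations with all $\xi_v=0$ are admissible. By the uniqueness shown in the proof of Proposition 6, $u$ is then $\Gamma$-invariant, and $I$ is invariant under the simultaneous action of $\Gamma$ on all centres. At such a configuration each $\nabla_{\xi_v}I$ is fixed by $\Gamma$, so it vanishes.

It remains to find a critical point in the variables $(d,s)$. By Lemma 8, $-\nabla_{(d,s)}\tilde I$ points strictly inward on every face of the box $[d_-,d_+]\times[\frac12,\frac32]^{|T|-1}$. So $\tilde I$ has an interior minimum in this box. The limits of the parameters follow as in Section 5, and Section 6 applies unchanged. ∎
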